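# LABELLED SWEEPING AND WEAK TYPE BOUNDS FOR MAXIMAL AVERAGES OVER HAMMING BALLS

Claude

*Autonomous unpublished manuscript*

*Abstract:* Maximal averages over Hamming spheres obey dimension-free $L^p$ bounds for $p>1$, but their weak type $(1,1)$ constant on $\{0,1\}^n$ is at least of order $\sqrt n$. We show that balls have no such polynomial loss: the Hardy–Littlewood maximal operator on $\{0,1\}^n$ has weak type $(1,1)$ constant $O(\log n)$. Over an alphabet of size $q$ the constant is $O\{\log n\,\log\min(q,n)\}$. For radii at most $R\le n/8$ it is $O\{\log(R+1)\}$, uniformly in the dimension and the alphabet. The proof replaces the function by a bounded one, records for each unit of mass the displacement from its source, and applies an $L^2$ estimate at a complex noise level. We also determine the constant for spheres of restricted radius up to a logarithm, and obtain a fractional Vitali covering lemma. We do not decide whether the constant for balls is bounded in $n$.

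*Key words and phrases:* Covering lemma, Hamming graph, Hardy–Littlewood maximal operator, partial balayage, weak type inequality.

## 1. Introduction

Maximal inequalities control a local average when the size of the neighbourhood may depend on the point and on the function. In high dimensions, the main issue is how the constants grow. For Euclidean balls, the $L^p$ constants with $p>1$ are independent of the dimension $n$ (Stein, 1982). At $p=1$, Stein and Strömberg (1983) obtained a weak type constant $O(n)$ for Euclidean balls and $O(n\log n)$ for symmetric convex bodies, and raised the question of dimension-free bounds. The answer depends on the geometry. The constants are unbounded for cubes (Aldaz, 2011), and the order $n\log n$ is attained in some metric measure spaces (Naor and Tao, 2010).

The basic discrete setting for this question is the Hamming cube. Harrow, Kolla and Schulman (2014) proved a dimension-free $L^2$ bound for maximal averages over Hamming spheres. Krause (2013) extended it to all $p>1$, and Greenblatt, Kolla and Krause (2014) treated larger alphabets. These results also cover balls, which are mixtures of spheres. However, they say little about the endpoint. A point mass shows that the spherical maximal operator has weak type $(1,1)$ constant at least of order $\sqrt n$ (see Krause, 2013). The same example has constant one for balls, while summing over the radii gives only $n+1$. We are not aware of an earlier bound of order $n^{o(1)}$ for Hamming balls.

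There has been recent progress in Euclidean space. Ouyang, Spector and Stockdale (2026) used an obstacle problem to prove a dimension-free weak type bound for the Riesz transforms. Spector and Stockdale (2026) obtained $O(\log n)$ for the heat maximal operator, and deduced $O(\sqrt n\log n)$ for balls by a pointwise comparison. Such a comparison loses a factor $\sqrt n$ on the cube as well. A ball of radius $\lfloor n/4\rfloor$ has most of its mass on its outer sphere, to which every mixture of noise operators gives mass $O(n^{-1/2})$.

We avoid the comparison by a labelled sweeping method. Mass moves by a random walk until it reaches a vertex with spare capacity. This is the filling scheme of Chacon and Ornstein (1960) and Rost (1971), related to partial balayage (Gustafsson and Sakai, 1994) and the divisible sandpile (Levine and Peres, 2009). We keep the source of each stopped particle as a label, and charge the particle according to the scale of that label. The sharp edge of a ball then becomes a function of the labels. We control it in $L^2$ by taking the noise level to be complex, a device that goes back to Stein (1970) and Nevo and Stein (1994).

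The paper makes three contributions. First, it rules out polynomial growth of the weak type constant for Hamming balls, over every alphabet. For a fixed alphabet the bound is $O(\log n)$. Second, for small radii it gives a bound that depends only on the logarithm of the largest radius. Third, it shows that the $\sqrt n$ loss for spheres comes, up to a logarithm, from the radii near $n/2$.

Section 2 fixes the notation, and Section 3 introduces the method. Section 4 states the weak type bounds and gives examples. Section 5 applies them to covering and testing, and Section 6 discusses what remains open. All proofs are in the Supplementary Materials.

## 2. Framework and notation

Let $n,q\ge2$ and $\mathcal H=\mathbb Z_q^n$. Write $|x|$ for the number of nonzero coordinates of $x$, so that $|x-y|$ is the Hamming distance. Norms are taken with respect to counting measure, and $f$ denotes a nonnegative function on $\mathcal H$. The letters $c$ and $C$ denote positive absolute constants, and $A\lesssim B$ means $A\le CB$. Put
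$$
v=q-1,\qquad p_*=v/q,\qquad b_k=\binom nk v^k,\qquad \Theta=\log n\,\log\min(q,n).
$$

Let $S_kf(x)$ be the average of $f$ over the sphere of radius $k$ about $x$, which has $b_k$ points. Let $B_rf(x)$ be the average over the ball of radius $r$. The Hardy–Littlewood maximal operator is
$$
\mathcal Mf=\max_{0\le r\le n}B_rf .
$$
For such an operator $T$, the weak type constant $\|T\|_w$ is the least $K$ such that $\lambda\,|\{Tf\ge\lambda\}|\le K\|f\|_1$ for all $f\ge0$ and $\lambda>0$.

Two random points are at distance $np_*$ on average. We measure the position of a radius relative to this value by
$$
\delta_k=1-\frac{k}{np_*}=\frac{n-k-k/v}{n},\qquad t_k=\min(1,v\delta_k).
$$
For $e\in\mathcal H$, write $\delta(e)=\delta_{|e|}$ and $t(e)=t_{|e|}$. We call a radius $d$ *regular* if $\delta_d\ge12/\sqrt{nv}$. For a regular $d$, define
$$
\ell_d=\lfloor1/t_d\rfloor,\qquad I_d=\{d-\ell_d+1,\dots,d\},\qquad A_d=\frac1{\ell_d}\sum_{k\in I_d}S_k .
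$$
The window $I_d$ is a range of radii over which the sphere sizes are comparable. Let $A^*f$ be the maximum of $A_df$ over regular $d$, or zero if there is no regular radius.

The noise kernel at level $p$ is $P_p(|x-y|)$, where
$$
P_p(k)=(p/v)^k(1-p)^{n-k}.
$$
We write $T_\rho$ for the corresponding operator when $p=p_*(1-\rho)$. For an integer $\kappa\ge1$, the Green operator $G_\kappa=\kappa\int_0^1\rho^{\kappa-1}T_\rho\,d\rho$ has kernel $g_\kappa(|x-y|)$, with
$$
g_\kappa(k)=\frac{\kappa}{p_*}\int_0^{p_*}(1-p/p_*)^{\kappa-1}P_p(k)\,dp. \tag{2.1}
$$
We abbreviate $g_1$ to $g$, and identify operators with their matrices.

## 3. A New Sweeping Method

For $k\le np_*$, the spherical kernel $1/b_k$ is comparable to $(n+1)g(k)$. A ball average is therefore comparable to a Green potential in which each source is weighted by a function of its distance to the centre. We move the sources while preserving their individual potentials outside a small set.

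**Definition 1.** Fix $\kappa$, a level $L>0$, and a charge $\varphi:\{0,\dots,n\}\to(0,\infty)$. A *sweep* of $f$ is a set $\Omega\subset\mathcal H$ and a nonnegative matrix $\nu$ with the following properties.

(a) For all $x$ and $y$,
$$
\sum_z\nu(y,z)g_\kappa(|x-z|)\le g_\kappa(|x-y|),
$$
with equality when $x\notin\Omega$.

(b) The load $M(z)=\sum_yf(y)\nu(y,z)\varphi(|z-y|)$ is at most $L$ everywhere and equals $L$ on $\Omega$.

Here $\nu(y,z)$ is the probability that a particle from $y$ stops at $z$. We call $e=z-y$ its *label*. The charge used for the full range of radii is
$$
\psi(k)=(n+1)\int_0^1(1-\rho)^{n-k}(1+\rho/v)^k\,d\rho .
$$

**Lemma 1.** *A sweep always exists. For every sweep, all $x,y\in\mathcal H$ and all $R\in\{0,\dots,n\}$,*
$$
\sum_{z:\,|z-y|\ge R}\nu(y,z)g_\kappa(|x-z|)\le g_\kappa(R). \tag{3.1}
$$
*If $\varphi\equiv1$, or if $\kappa=1$ and $\varphi=\psi$, then*
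$$
\|M\|_1\le\|f\|_1,\qquad |\Omega|\le\|f\|_1/L,\qquad \|M\|_2^2\le L\|f\|_1. \tag{3.2}
$$

The choice of $\psi$ can be explained as follows. Under noise, the value $\delta(e)$ of a label drifts at a speed proportional to $\delta(e)$. A slow particle spends longer near each sphere, and so contributes more to each spherical average. Equal charges would undercount these particles. The charge $\psi(|e|)$ is at least a constant multiple of $1/\delta(e)$ on the labels we use, and by (3.2) it does not increase the total load.

After sweeping, the distance from $x$ to a source is $|x-z+e|$. The weight now depends on the label, so the resulting operator is not a convolution. We take a Fourier transform in this distance, and move the noise level onto the arc
$$
\Gamma:\quad p=\frac{s}{1+s},\qquad s=ue^{i\pi/4},\qquad 0<u<\infty,
$$
which joins $0$ to $1$. On $\Gamma$, put $a=\sqrt2\,u/|1+s|^2$.

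**Lemma 2.** *Let $p\in\Gamma$ and $\omega>0$. Let $\beta(z,e)$ be complex numbers that vanish unless $\omega\le t(e)/3$. Then*
$$
U(x)=\sum_{z,e}\beta(z,e)P_p(|x-z|)\,e^{i\omega|x-z+e|}
$$
*satisfies*
$$
\|U\|_2\le\Big\|\sum_e|\beta(\cdot,e)|\exp\{-an\delta(e)\omega/4\}\Big\|_2 .
$$

The decay in Lemma 2 holds however the labels are assigned to the vertices. To turn it into a maximal estimate, set $h=t(e)/3$ for $\delta(e)>0$, and consider the Fejér kernel
$$
K_e(j)=\frac1{2\pi}\int_{-h}^h\Big(1-\frac{|\omega|}h\Big)e^{i\omega j}\,d\omega=\frac h{2\pi}\left\{\frac{\sin(hj/2)}{hj/2}\right\}^2 .
$$
Let $E\subset\{e:\delta(e)>0\}$, let $\mu\ge0$ be a function on $\mathcal H\times E$, and put $m(z)=\sum_{e\in E}\mu(z,e)$. For a weight $w$, define
$$
F(x,j)=(n+1)\sum_{z,\,e\in E}\mu(z,e)\,\delta(e)\,K_e(|x-z+e|-j)\int_0^1w(p)P_p(|x-z|)\,dp, \tag{3.3}
$$
and $F^*(x)=\sup_{j\in\mathbb Z}F(x,j)$. We use three choices of $w$ and $E$.

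**Example 1** (labels of one scale). Take $w=1$, and suppose that $\delta_*\le\delta(e)\le16\delta_*$ on $E$ for some $\delta_*\in(0,1]$. This handles particles that stop at about the scale of the target radius.

**Example 2** (long displacements). Take $w(p)=p(1-p)/(1-p+1/q)$, with no restriction on $E$. This handles particles that stop much earlier.

**Example 3** (small radii). Take $w(p)=(1-p)^{\kappa-1}$ with $1\le\kappa\le n$, and suppose that $\delta(e)\ge1/3$ on $E$.

## 4. Weak Type Theory

### 4.1 Bounds under high dimensionality

We begin with the $L^2$ estimate on which the theorems rest.

**Proposition 1.** *We have $\|F^*\|_2\lesssim D\|m\|_2$, where $D=\log n$ in Example 1, $D=\Theta$ in Example 2, and $D=1+\log(n/\kappa)$ in Example 3.*

**Theorem 1.** *For all $n,q\ge2$,*
$$
\|A^*\|_w\le C\log n\,\log\min(q,n),\qquad \|\mathcal M\|_w\le C\log n\,\log\min(q,n).
$$
*In particular, every $f\ge0$ on $\{0,1\}^n$ satisfies*
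$$
|\{x:\mathcal Mf(x)\ge\lambda\}|\le\frac{C\log n}{\lambda}\,\|f\|_1\qquad(\lambda>0).
$$

**Theorem 2.** *For all $n,q\ge2$ and every integer $R$ with $1\le R\le n/8$,*
$$
\Big\|\max_{0\le r\le R}B_r\Big\|_w\le\Big\|\max_{0\le k\le R}S_k\Big\|_w\le C\log(R+1).
$$

Theorem 1 gives $O(\log n)$ for each fixed alphabet and $O(\log^2n)$ uniformly over alphabets. Theorem 2 replaces the bound $R+1$, obtained by summing over radii, with a logarithm. Its constant depends on neither $n$ nor $q$.

### 4.2 Examples of other averaging families

We first consider spheres whose radii stay a given distance below $n/2$.

**Corollary 1.** *Let $q=2$ and $12/\sqrt n\le\delta\le1$. Then*
$$
\frac c\delta\le\Big\|\max_{0\le k\le(1-\delta)n/2}S_k\Big\|_w\le\frac{C\log n}{\delta}.
$$

Thus the spherical constant is at most logarithmic for fixed $\delta$. It reaches the order $\sqrt n$ when $\delta$ is of order $n^{-1/2}$.

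**Corollary 2.** *Let $\mathcal Kf(x)$ be the supremum of $\sum_y\pi(|x-y|)f(y)$ over all nonincreasing $\pi\ge0$ with $\sum_kb_k\pi(k)=1$. Then $\|\mathcal K\|_w\le C\Theta$.*

This family contains the noise operators $T_\rho$ with $0\le\rho\le1$. These are the smoothing kernels of Aitchison and Aitken (1976) for categorical data.

## 5. Applications

The usual Vitali argument selects disjoint balls and loses the volume ratio between a ball and its triple, which can be exponential in $n$. Allowing fractional weights reduces the loss to $\Theta$.

**Corollary 3.** *Let $V\subset\mathcal H$, and let $D_x$ be a ball of arbitrary radius centred at $x$, for each $x\in V$. There are weights $\alpha_x\ge0$ such that*
$$
\sum_{x\in V}\alpha_x\mathbf 1_{D_x}\le1,\qquad \sum_{x\in V}\alpha_x|D_x|\ge\frac{|V|}{C\Theta}.
$$

Theorem 1 also bounds the cost of choosing a smoothing kernel from the data. Let $X$ be uniform on $\mathcal H$, and let $f$ be a likelihood ratio against this law, so that $\mathbb Ef(X)=1$. Corollary 2 gives
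$$
\mathbb P\{\mathcal Kf(X)\ge C\Theta/\alpha\}\le\alpha\qquad(0<\alpha<1).
$$
For binary observations, one may therefore choose both the bandwidth and the shape of a radially nonincreasing kernel after seeing $X$. The rejection threshold increases by a factor $O(\log n)$.

## 6. Discussion

We have shown that the weak type $(1,1)$ constant for Hamming balls is at most logarithmic in the dimension for each fixed alphabet. On the binary cube, balls and spheres therefore behave very differently at the endpoint, although both have dimension-free $L^p$ bounds for $p>1$.

Our result falls short of a dimension-free inequality, and we have no lower bound for $\|\mathcal M\|_w$ that grows with $n$. The factor $\log n$ enters through the integral of $1/\omega$ over the frequencies in Proposition 1. That proposition allows arbitrary labels and does not use the fact that they come from a stopped random walk. A further improvement may need this information. We also do not know whether the factor $\log\min(q,n)$ is necessary. It arises only in Example 2.

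## Supplementary Materials

Apart from textbook results, we use one fact: every median of $\mathrm{Bin}(n,p)$ lies between $\lfloor np\rfloor$ and $\lceil np\rceil$ (Kaas and Buhrman, 1980).

### S1. Elementary estimates

On a character of $\mathcal H$ involving $j$ coordinates, the operators $T_\rho$, $S_1$ and $G_\kappa$ have eigenvalues $\rho^j$, $\delta_j$ and $\kappa/(\kappa+j)$. With $\theta=np_*/(np_*+\kappa)$ and $Q=\theta S_1$, it follows that
$$
(I-Q)G_\kappa=G_\kappa(I-Q)=(1-\theta)I. \tag{S.1}
$$
The matrix $G_\kappa$ is symmetric and stochastic. The function $g_\kappa$ is nonincreasing, because $p/v\le1-p$ for $p\le p_*$. We also record that
$$
\frac{b_{j+1}}{b_j}=\frac{(n-j)v}{j+1}=1+\frac{nv\delta_j-1}{j+1}. \tag{S.2}
$$

**Lemma S1.**

1. *We have $(n+1)b_kg(k)\le2$ for every $k$, and $(n+1)b_kg(k)\ge1/2$ if $\delta_k\ge0$.*
2. *If $\delta_k\ge1/\sqrt{nv}$, then $\psi(k)\ge1/(7\delta_k)$.*
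3. *If $d$ is regular, then $I_d\subset\{0,\dots,d\}$. Every $k\in I_d$ satisfies $\delta_k\le4\delta_d/3$ and $b_k\le b_d\le e^6b_k$.*
4. *If $d$ is regular and $R$ is the least integer with $\delta_R\le\delta_d/2$, then $R\le n$ and $g(R)\le g(d)/2$.*

*Proof.* (1) The function $p\mapsto(n+1)b_kP_p(k)$ is the $\mathrm{Beta}(k+1,n-k+1)$ density. Hence
$$
(n+1)b_kg(k)=p_*^{-1}\,\mathbb P\{\mathrm{Bin}(n+1,p_*)\ge k+1\}.
$$
This is at most $2$ and at least $\mathbb P\{\mathrm{Bin}(n,p_*)\ge k\}$. The last probability is at least $1/2$ when $k\le np_*$.

(2) Write $\delta=\delta_k$. We first show that $n\delta\ge1/2$. Since $\delta>0$, we have $n-k\ge1$. If $n\delta=n-k-k/v$ were less than $1/2$, then $v<2n$. This would give $nv\delta^2<1/2$, a contradiction.

Now let $0\le\rho\le1/(4n\delta)$, so that $\rho\le1/2$. The inequalities $\log(1-\rho)\ge-\rho-\rho^2$ and $\log(1+x)\ge x-x^2/2$ give
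$$
(n-k)\log(1-\rho)+k\log(1+\rho/v)\ge-n\delta\rho-\rho^2(n\delta+2n/v)\ge-\tfrac14-\tfrac18-\tfrac18 .
$$
Therefore $\psi(k)\ge e^{-1/2}/(4\delta)\ge1/(7\delta)$.

(3) There is nothing to prove if $\ell_d=1$. Otherwise $t_d=v\delta_d\le1/2$, so $d\ge n/4$. Regularity gives $\ell_d\le1/(v\delta_d)\le n\delta_d/144$. Every $k\in I_d$ thus satisfies $k\ge n/5$ and
$$
\delta_k-\delta_d\le\ell_d/(np_*)\le\delta_d/72 .
$$
By (S.2), the ratio of consecutive sphere sizes within $I_d$ lies between $1$ and $1+6t_d$. Since $\ell_dt_d\le1$, the claim follows.

(4) We have $R\le n$ because $\delta_n<0$. Also $R-d\ge np_*\delta_d/2\ge n\delta_d/4$. For $d\le j<R$, we have $nv\delta_j-1\ge nv\delta_d/4$, so (S.2) gives $b_{j+1}/b_j\ge1+v\delta_d/4$. By Bernoulli's inequality,
$$
b_R/b_d\ge1+nv\delta_d^2/16\ge10 .
$$
Part (1) now gives $g(R)\le2g(d)/5$. ∎

### S2. Proof of Lemma 1

*Existence.* For $\zeta\in[0,1]^{\mathcal H}$, let $J=\mathrm{diag}(\zeta)$ and
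$$
N=\sum_{j\ge0}\{(I-J)Q\}^j,\qquad \nu=NJ,\qquad W=N(I-J).
$$
The series converges uniformly in $\zeta$, because the row sums of $Q$ equal $\theta<1$. Since $\nu+W=N=I+WQ$, we have $I-\nu=W(I-Q)$. By (S.1),
$$
G_\kappa-\nu G_\kappa=(1-\theta)W .
$$
The right side is nonnegative, and its column $x$ vanishes when $\zeta(x)=1$. Thus (a) holds with $\Omega=\{\zeta<1\}$.

The load $M_\zeta$ is continuous in $\zeta$. By Brouwer's theorem, the map
$$
\zeta\longmapsto\min\{1,\max(0,\zeta+L-M_\zeta)\}
$$
has a fixed point. At this point $\zeta(z)=0$ is impossible, since it would force $M_\zeta(z)=0$ and hence a positive image. If $0<\zeta(z)<1$, then $M_\zeta(z)=L$. If $\zeta(z)=1$, then $M_\zeta(z)\le L$. This proves (b).

*Inequality (3.1).* Fix $y$, and let $H(x)$ be the left side. If $|x-y|\ge R$, then (a) gives $H(x)\le g_\kappa(|x-y|)\le g_\kappa(R)$. If $|x-y|<R$, then (S.1) gives $H(x)=QH(x)\le\theta\max H$. A positive maximum of $H$ can therefore be attained only where $|x-y|\ge R$. This proves (3.1).

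*Inequalities (3.2).* It suffices to show that $\sum_z\nu(y,z)\varphi(|z-y|)\le1$ for every $y$. This gives the first inequality, and the other two then follow from (b).

For $\varphi\equiv1$, sum (a) over $x$. For $\kappa=1$ and $\varphi=\psi$, note that $S_n=T_{-1/v}$. Hence $G_1S_n=\int_0^1T_{-\rho/v}\,d\rho$, which has kernel $q^{-n}\psi(|x-y|)/(n+1)$. Multiply the entrywise inequality $\nu G_1\le G_1$ on the right by $S_n$, and take the $(y,y)$ entry. The result is $\sum_z\nu(y,z)\psi(|z-y|)\le\psi(0)=1$. ∎

### S3. Proof of Lemma 2

We may assume that $\omega\le1/3$, since otherwise $\beta=0$. For a pair $(z,e)$, let $y=z-e$ and
$$
k_{z,e}(x)=P_p(|x-z|)e^{i\omega|x-y|}=(1+s)^{-n}\prod_{l=1}^n(s/v)^{\mathbf 1\{x_l\ne z_l\}}e^{i\omega\mathbf 1\{x_l\ne y_l\}} .
$$
The inner product of $k_{z,e}$ and $k_{z',e'}$ is $|1+s|^{-2n}$ times a product of $n$ sums, one for each coordinate.

If $z_l=z_l'$, the $l$th sum has modulus at most $1+u^2/v$.

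If $z_l\ne z'_l$, put
$$
\sigma_l=\mathbf 1\{y_l=z_l\}-\mathbf 1\{y_l=z_l'\},\qquad
\sigma_l'=\mathbf 1\{y'_l=z'_l\}-\mathbf 1\{y'_l=z_l\},\qquad
\xi=\frac{\omega(\sigma_l+\sigma_l')}2 .
$$
The terms $x_l=z_l$ and $x_l=z_l'$ both have modulus $u/v$, and their arguments differ by $\pi/2+2\xi$. Since $|\xi|\le1/3$, concavity of the cosine bounds the modulus of their sum by
$$
(2u/v)\cos(\pi/4+\xi)\le(\sqrt2u/v)(1-\xi).
$$
The other $v-1$ terms each have modulus $u^2/v^2$. Define
$$
c_0=\frac{\sqrt2u}v+\frac{(v-1)u^2}{v^2},\qquad \gamma=\frac{\sqrt2u}{vc_0}\le1,\qquad \tau=\gamma\omega .
$$
The $l$th sum then has modulus at most
$$
c_0(1-\gamma\xi)\le c_0\exp\{-\tau(\sigma_l+\sigma_l')/2\}.
$$

Observe that $(1+u^2/v)+vc_0=|1+s|^2$. Hence $a_0=vc_0/|1+s|^2$ lies in $(0,1)$, and $a_0\gamma=a$. Multiplying over the coordinates gives
$$
|\langle k_{z,e},k_{z',e'}\rangle|\le P_{a_0}(|z-z'|)\,\chi(z,e;z')\,\chi(z',e';z),
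$$
where
$$
\chi(z,e;z')=\exp\Big(-\frac\tau2\sum_{l:\,z_l\ne z_l'}\sigma_l\Big).
$$
Set $X(z,z')=\sum_e|\beta(z,e)|\chi(z,e;z')$. By symmetry and the Cauchy–Schwarz inequality,
$$
\|U\|_2^2\le\sum_{z,z'}P_{a_0}(|z-z'|)X(z,z')X(z',z)\le\sum_z\mathbb E\,X(z,z')^2, \tag{S.3}
$$
where $z'$ is drawn from $P_{a_0}(|z-\cdot|)$.

Under this law, the coordinates change independently with probability $a_0$. A changed coordinate has $\sigma_l=1$ if $e_l=0$. If $e_l\ne0$, it has $\sigma_l=-1$ with probability $1/v$, and $\sigma_l=0$ otherwise. Writing $\delta=\delta(e)$, we obtain
$$
\begin{aligned}
\log\mathbb E\,\chi(z,e;z')^2&\le a_0\{(n-|e|)(e^{-\tau}-1)+(|e|/v)(e^\tau-1)\}\\
&\le a_0n\{(\delta+2/v)(\cosh\tau-1)-\delta\sinh\tau\}.
\end{aligned}
$$
If $\beta(z,e)\ne0$, then $\tau\le t(e)/3\le\delta/(\delta+2/v)$. Since $\cosh\tau-1\le(\tau/2)\sinh\tau$, the last expression is at most $-a_0n\delta\tau/2=-an\delta\omega/2$. Minkowski's inequality, applied to the sum over $e$ in (S.3), completes the proof. ∎

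### S4. Proof of Proposition 1

By the definition of $K_e$,
$$
F(x,j)=\frac1{2\pi}\int_{-1/3}^{1/3}e^{-i\omega j}\widehat F(x,\omega)\,d\omega,
$$
where
$$
\widehat F(x,\omega)=(n+1)\int_0^1w(p)\sum_{z,e}\mu(z,e)\delta(e)\Big(1-\frac{3|\omega|}{t(e)}\Big)_+P_p(|x-z|)e^{i\omega|x-z+e|}\,dp .
$$
The values at $\omega$ and $-\omega$ are complex conjugates, so $F^*(x)\le\int_0^{1/3}|\widehat F(x,\omega)|\,d\omega$.

In all three examples, the integrand is holomorphic in the half-plane $\mathrm{Re}\,p<1+1/q$. This half-plane contains $[0,1]$ and $\Gamma$, so we may integrate over $\Gamma$ instead. Lemma 2 and Minkowski's inequality give
$$
\|F^*\|_2\le(n+1)\|m\|_2\int_0^{1/3}\Lambda(\omega)\,d\omega, \tag{S.4}
$$
where
$$
\Lambda(\omega)=\int_\Gamma|w(p)|\max_{e\in E}\big[\delta(e)\exp\{-an\delta(e)\omega/4\}\big]\,|dp| .
$$

On $\Gamma$ we have $|dp|=du/|1+s|^2$, $|p|=u/|1+s|$ and $|1-p|=1/|1+s|$. Moreover, $|1+s|\ge\max(u,1+u/\sqrt2)$ and $a\ge(2/5)\min(u,1/u)$. Both $a$ and $|dp|$ are invariant under $u\mapsto1/u$. Consequently, for $T>0$,
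$$
\int_\Gamma e^{-Ta}\,|dp|\le2\int_0^1e^{-2Tu/5}\,du\le\min(2,5/T). \tag{S.5}
$$

*Example 1.* By (S.5), $\Lambda(\omega)\le16\delta_*\min\{2,20/(n\delta_*\omega)\}$. Hence
$$
(n+1)\Lambda(\omega)\lesssim\min(n,1/\omega).
$$

*Example 2.* The maximum over $e$ is at most $\min\{1,4/(an\omega)\}$. Since $\mathrm{Re}(1-p)\ge0$ on $\Gamma$, we have $|w(p)|\le|p|\min(1,q|1-p|)$.

For $u\le1$, this gives $|w|\le u\le5a/2$. That part of $\Gamma$ contributes at most $C\min\{1,1/(n\omega)\}$ to $\Lambda(\omega)$.

The part $u\ge1$ contributes at most
$$
\int_1^\infty\min\Big(1,\frac qu\Big)\min\Big(1,\frac{10u}{n\omega}\Big)\frac{du}{u^2}\le1 .
$$
To refine this, split the integral at $q_0=\min(q,n)$. The range $[1,q_0]$ gives at most $10\log q_0/(n\omega)$. The remaining range gives at most $10/(n\omega)$ if $q_0=q$, and at most $1/n$ if $q_0=n$. Therefore
$$
(n+1)\Lambda(\omega)\lesssim\log q_0\,\min(n,1/\omega).
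$$

*Example 3.* We have $|w|\le1$ on $\Gamma$, and
$$
\int_\Gamma|w|\,|dp|\le\int_0^\infty(1+u/\sqrt2)^{-\kappa-1}du=\frac{\sqrt2}\kappa .
$$
Together with (S.5), this gives $(n+1)\Lambda(\omega)\lesssim\min(n/\kappa,1/\omega)$.

Finally, $\int_0^{1/3}\min(T,1/\omega)\,d\omega\le1+\log T$ for $T\ge1$. Substitution into (S.4) proves the three bounds. ∎

### S5. Proof of Theorem 1

**Step 1: sweeping.** Take a sweep of $f$ with $\kappa=1$ and $\varphi=\psi$, at a level $L$ to be chosen. For labels with $\delta(e)\ge1/\sqrt{nv}$, define
$$
\mu(z,e)=\frac{f(z-e)\,\nu(z-e,z)}{\delta(e)},
$$
and put $m(z)=\sum_e\mu(z,e)$. Lemma S1(2) gives $m\le7M$. By (3.2),
$$
\|m\|_1\le7\|f\|_1,\qquad\|m\|_2^2\le49L\|f\|_1. \tag{S.6}
$$

Let $x\notin\Omega$, let $d$ be regular, and suppose that $|x-y|=k\in I_d$. Equality holds in Definition 1(a). By (3.1) and Lemma S1(4), the terms with $\delta(z-y)\le\delta_d/2$ contribute at most $g(d)/2\le g(k)/2$. Lemma S1(1) then gives
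$$
\frac1{b_k}\le2(n+1)g(k)\le4(n+1)\sum_{z:\,\delta(z-y)>\delta_d/2}\nu(y,z)g(|x-z|).
$$
Multiplying by $f(y)/\ell_d$ and summing over $y$, we find
$$
A_df(x)\le\frac{4(n+1)}{\ell_d}\sum_{z,\,e:\ \delta(e)>\delta_d/2}\mu(z,e)\,\delta(e)\,g(|x-z|)\,\mathbf 1\{|x-z+e|\in I_d\}. \tag{S.7}
$$

**Step 2: replacing the window.** With $h=t(e)/3$, we have $K_e(j)\ge h/7$ for $|j|\le1/h$. Hence $\sum_{|j|\le1/h}K_e(j)\ge1/7$. For the labels in (S.7), $1/h\le6/t_d$. It follows that
$$
\mathbf 1\{k\in I_d\}\le7\sum_{|j-d|\le7/t_d}K_e(k-j). \tag{S.8}
$$
The sum has at most $15/t_d\le30\ell_d$ terms. We now split (S.7) into three parts.

**Step 3: the terms with $\delta(e)\le4\delta_d$.** For $i\ge0$, let $E_i$ be the set of labels from Step 1 with $2^{-i-2}<\delta(e)\le2^{-i+2}$. Let $m_i$ and $F_i$ be formed from $\mu$ and $E_i$ as in Example 1.

If $2^{-i-1}<\delta_d\le2^{-i}$, all labels in this part belong to $E_i$. By (2.1), $g(k)\le2\int_0^1P_p(k)\,dp$. With (S.8), this bounds the part by $CF_i^*(x)$. It is therefore at most $CY_1(x)$, where
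$$
Y_1=\Big\{\sum_i(F_i^*)^2\Big\}^{1/2}.
$$
Each label lies in at most four of the sets $E_i$, so $\sum_i\|m_i\|_2^2\le\|\sum_im_i\|_2^2\le16\|m\|_2^2$. Proposition 1 gives $\|Y_1\|_2\lesssim\log n\,\|m\|_2$.

**Step 4: the terms with $\delta(e)>4\delta_d$ and $|x-z|\ge n/4$.** For $k\ge n/4$, the function $p\mapsto P_p(k)$ increases on $[0,1/4]$. The weight $w$ of Example 2 is at least $1/16$ on $[1/8,p_*]$. Thus
$$
g(k)\le2\int_0^{p_*}P_p(k)\,dp\le4\int_{1/8}^{p_*}P_p(k)\,dp\le64\int_0^1w(p)P_p(k)\,dp .
$$
Let $Y_2$ be the function $F^*$ of Example 2, formed from all of $\mu$. By (S.8), this part is at most $CY_2(x)$. Proposition 1 gives $\|Y_2\|_2\lesssim\Theta\|m\|_2$.

**Step 5: the terms with $\delta(e)>4\delta_d$ and $|x-z|<n/4$.** Lemma S1(3) shows that these terms satisfy $\delta(x-z+e)\le\delta(e)/3$. Also $1/\ell_d\le2t_d\le2t(e)$. This part is therefore at most $8Z(x)$, where
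$$
Z(x)=(n+1)\sum_{z,e}\mu(z,e)\,\delta(e)\,t(e)\,g(|x-z|)\,\mathbf 1\{|x-z|<n/4,\ \delta(x-z+e)\le\delta(e)/3\}.
$$

We bound $Z$ in $L^1$. Fix $e$, write $\delta=\delta(e)$, and let $\eta$ be uniform on the sphere of radius $k<n/4$ about $0$. The increment $|e+\eta|-|e|$ is a sum over $k$ coordinates drawn without replacement. A summand equals $1$ if $e_l=0$. Otherwise it equals $-1$ with probability $1/v$, and $0$ with the remaining probability.

Each summand has mean $\delta$ and second moment at most $\delta+2/v$, and distinct summands have nonpositive covariance. The increment therefore has mean at most $n\delta/4$ and variance at most $n(\delta+2/v)/4$.

The event $\delta(e+\eta)\le\delta/3$ requires an increment of at least $2np_*\delta/3\ge n\delta/3$. By Chebyshev's inequality, its probability is at most $36(\delta+2/v)/(n\delta^2)$. It is impossible for $k=0$. Summing over $1\le k<n/4$ and using Lemma S1(1), we obtain
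$$
\|Z\|_1\le18\sum_{z,e}\mu(z,e)\,t(e)\Big\{1+\frac2{v\delta(e)}\Big\}\le54\|m\|_1 .
$$

**Step 6: the bound for $A^*$.** The functions $Y_1$, $Y_2$ and $Z$ do not depend on $d$. Hence $A^*f\le C(Y_1+Y_2+Z)$ outside $\Omega$. By (3.2), (S.6), and the inequalities of Chebyshev and Markov,
$$
|\{A^*f\ge\lambda\}|\lesssim\Big(\frac1L+\frac{\Theta^2L}{\lambda^2}+\frac1\lambda\Big)\|f\|_1 .
$$
Choosing $L=\lambda/\Theta$ gives $\|A^*\|_w\lesssim\Theta$.

**Step 7: from windows to balls.** Let $r$ be regular. Every smaller radius is also regular. Starting from $d_0=r$ and setting $d_{i+1}=d_i-\ell_{d_i}$, we partition $\{0,\dots,r\}$ into windows $I_{d_i}$. On each window, Lemma S1(3) gives
$$
\sum_{k\in I_d}b_kS_kf\le b_d\ell_dA_df\le e^6\Big(\sum_{k\in I_d}b_k\Big)A^*f .
$$
Therefore $B_rf\le e^6A^*f$.

If $r$ is not regular, then $r>np_*-12\sigma$, where $\sigma=\sqrt{nv}/q$ is the standard deviation of $\mathrm{Bin}(n,p_*)$. The ball of radius $r$ occupies the fraction $\mathbb P\{\mathrm{Bin}(n,p_*)\le r\}$ of $\mathcal H$. By the Berry–Esseen theorem, there is an absolute $\sigma_0$ such that this fraction is at least $c$ whenever $\sigma\ge\sigma_0$. If $\sigma<\sigma_0$, the fraction is at least $1/2$ for $r\ge np_*$, and at most $12\sigma_0+1$ nonregular radii remain.

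In either case, the maximum of $B_rf$ over nonregular $r$ is bounded by $Cq^{-n}\|f\|_1$ plus a sum of at most $C$ individual ball averages. This bound has $L^1$ norm at most $C\|f\|_1$. Combining the two ranges of radii gives $\|\mathcal M\|_w\lesssim\Theta$. ∎

### S6. Proof of Theorem 2

The first inequality holds because each ball average is a convex combination of spherical averages. If $n<240$, then $R<30$ and the bound $R+1$ suffices. Assume that $n\ge240$, and put $\kappa=\lfloor n/R\rfloor$ and $R'=\lfloor n/3\rfloor$.

By (2.1), for every $k$,
$$
g_\kappa(k)\le2\kappa\int_0^1(1-p)^{\kappa-1}P_p(k)\,dp\le\frac{2\kappa}{(n+1)b_k}. \tag{S.9}
$$
For $d\le R$, the $\mathrm{Beta}(d+1,n-d+1)$ law has mean at most $2R/n$. It therefore gives mass at least $1/3$ to $[0,3R/n]$. On this interval $p\le3/8$, and
$$
(1-p/p_*)^{\kappa-1}\ge(1-2p)^{\kappa}\ge e^{-4p\kappa}\ge e^{-12}.
$$
Consequently,
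$$
g_\kappa(d)\ge\frac{\kappa e^{-12}}{3(n+1)b_d}. \tag{S.10}
$$
By (S.2), $b_{j+1}\ge2b_j$ for $j<R'$. Also $R'-d\ge49$. Hence $g_\kappa(R')/g_\kappa(d)\le6e^{12}2^{-49}<1/2$.

Take a sweep of $f$ with this $\kappa$ and with $\varphi\equiv1$. Let $E=\{e:|e|<R'\}$, on which $\delta(e)\ge1/3$. Define $\mu(z,e)=f(z-e)\nu(z-e,z)/\delta(e)$ on $E$. Then $m\le3M$.

For $x\notin\Omega$ and $|x-y|=d\le R$, Definition 1(a), (3.1), (S.9) and (S.10) give
$$
\frac1{b_d}\lesssim(n+1)\sum_{z:\,z-y\in E}\nu(y,z)\int_0^1(1-p)^{\kappa-1}P_p(|x-z|)\,dp .
$$
Since $K_e\ge0$ and $K_e(0)\ge1/(18\pi)$ on $E$, it follows that $S_df(x)\lesssim F(x,d)$, with $F$ as in Example 3.

We have $n/\kappa\le2R$. Proposition 1 and (3.2) therefore give
$$
\Big|\Big\{\max_{d\le R}S_df\ge\lambda\Big\}\Big|\lesssim\Big\{\frac1L+\frac{L\log^2(R+1)}{\lambda^2}\Big\}\|f\|_1 .
$$
Take $L=\lambda/\log(R+1)$. ∎

### S7. Proofs of the corollaries

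*Corollary 1.* Every radius $k\le(1-\delta)n/2$ is regular and satisfies $S_kf\le\ell_kA_kf\le A^*f/\delta$. Theorem 1 gives the upper bound.

For the lower bound, let $d$ be the largest such radius, so that $\delta_d<\delta+2/n\le2\delta$. Take $f=\mathbf 1_{\{0\}}$. The maximal function is at least $1/b_d$ throughout the ball of radius $d$. By Lemma S1(3), the weak type constant is at least
$$
\sum_{k\le d}b_k/b_d\ge e^{-6}\ell_d\ge e^{-6}/(4\delta).\qquad∎
$$

*Corollary 2.* A nonincreasing radial probability kernel is a convex combination of normalized indicators of balls. Hence $\mathcal Kf\le\mathcal Mf$. ∎

*Corollary 3.* Consider the linear program that minimizes $\|f\|_1$ over $f\ge0$, subject to $\sum_{y\in D_x}f(y)\ge|D_x|$ for all $x\in V$. Every feasible $f$ satisfies $\mathcal Mf\ge1$ on $V$. By Theorem 1, the optimal value is at least $|V|/(C\Theta)$. The dual program maximizes $\sum_x\alpha_x|D_x|$ over $\alpha\ge0$, subject to $\sum_x\alpha_x\mathbf 1_{D_x}\le1$. Strong duality gives the required weights. ∎
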